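\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Singular Vectors on Nondegenerate Manifolds]{Singular Vectors on Nondegenerate Manifolds and Heights of Osculating Lattices}
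\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almost no point of a nondegenerate submanifold of $\R^n$ is a singular vector. We prove that the singular points have Hausdorff codimension at least $1/2$ in the submanifold, whatever $n$ is. More generally, the points whose diagonal orbit loses a proportion $\delta$ of its mass have codimension at least $\delta/2$. As a corollary, Wirsing's conjecture on approximation by algebraic numbers holds in every degree outside a set of dimension at most $1/2$. The proof adapts the method of transversality and integral inequalities that Khalil developed for self-similar fractals. In place of self-similarity, we use a family of lattices built from the osculating flag of a curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
This article concerns the dimension of the set of singular vectors on a curved submanifold of $\R^n$. Given $y\in\R^n$ and $\e>0$, consider the system
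\begin{equation}\label{eq:dir}
|a_0+a\cdot y|\le \e H^{-n},\qquad 0<\norm{a}_\infty\le H,\qquad (a_0,a)\in\Z\times\Z^n .
\end{equation}
Let $\DI_\e$ be the set of $y$ for which \eqref{eq:dir} is solvable for all large $H$. Dirichlet's theorem gives $\DI_1=\R^n$. The elements of $\Sing(n)=\bigcap_{\e>0}\DI_\e$ are called \textbf{singular}. Cheung \cite{Che} and Cheung and Chevallier \cite{CC} proved that $\Sing(n)$ has Hausdorff codimension $n/(n+1)$ for $n\geq2$.

A $C^\infty$ map $f$ from an open set $U\subset\R^d$ to $\R^n$ is \textbf{nondegenerate} if, at each point of $U$, its partial derivatives of positive order span $\R^n$. A submanifold is nondegenerate if its local parametrizations are. Every connected analytic submanifold that lies in no affine hyperplane is an example. Kleinbock and Weiss \cite{KW} showed that $\Sing(n)$ is null in every nondegenerate submanifold. This leaves the following question.

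\begin{question}\label{q:main}
Let $\M\subset\R^n$ be nondegenerate. Is $\dim_H(\Sing(n)\cap\M)<\dim\M$?
\end{question}

We know of no earlier answer even for the parabola. Our main result answers the question for all $\M$, with a gap that depends on neither $\M$ nor $n$.

\begin{maintheorem}\label{thm:A}
For every nondegenerate submanifold $\M\subset\R^n$,
\[
\dim_H\big(\Sing(n)\cap\M\big)\le\dim\M-\tfrac12 .
\]
\end{maintheorem}

Theorem~\ref{thm:A} is a case of a result on escape of mass. Put $N=n+1$, let $X$ be the space of unimodular lattices in $\R^N$, and write
\[
g_\sigma=\begin{pmatrix}e^{n\sigma/N}&0\\0&e^{-\sigma/N}I_n\end{pmatrix},\qquad
u(y)=\begin{pmatrix}1&y\\0&I_n\end{pmatrix}.
\]
By Dani's correspondence \cite{Dan}, $y$ is singular exactly when $g_\sigma u(y)\Z^N$ diverges in $X$ as $\sigma\to\infty$. For a map $f$, a compact set $Q\subset X$ and $0<\delta\le1$, let
\[
E_f(Q,\delta)=\Big\{x:\ \liminf_{T\to\infty}\frac1T\big|\{\sigma\in[0,T]: g_\sigma u(f(x))\Z^N\notin Q\}\big|\ge\delta\Big\},
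\]
and let $E_f(\delta)$ be the intersection of these sets over all $Q$.

\begin{maintheorem}\label{thm:B}
Let $U\subset\R^d$ be open and let $f:U\to\R^n$ be nondegenerate. Then
\[
\dim_H E_f(\delta)\le d-\frac\delta2\qquad(0<\delta\le1).
\]
If $d=1$, then $E_f(\delta)$ also has packing dimension at most $1-\delta/(n(n+1))$.
\end{maintheorem}

\begin{remark}
For $n=d=1$ and $f(x)=x$, the dimension of $E_f(\delta)$ equals $1-\delta/2$ \cite{KKLM,DFSU}. We do not claim that Theorems~\ref{thm:A} and~\ref{thm:B} are sharp for $n\geq 2$; see Question~\ref{q:sharp}.
\end{remark}

\subsection{Approximation by algebraic numbers}
Write $H(\alpha)$ for the naive height of an algebraic number $\alpha$. Wirsing \cite{Wir} conjectured that every transcendental real number is approximable by algebraic numbers of degree at most $n$ to every order below $n+1$. Theorem~\ref{thm:A} bounds the set of possible exceptions, even at the order $n+1$ itself.

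\begin{corollary}\label{cor:wir}
There is a set $\mathcal E\subset\R$ with $\dim_H\mathcal E\le1/2$ such that the following holds for all $\xi\notin\mathcal E$ and all $n\ge1$. The vector $(\xi,\dots,\xi^n)$ is not singular, and for some $C=C(\xi,n)$ there are infinitely many real algebraic numbers $\alpha$ of degree at most $n$ with
\[
|\xi-\alpha|\le C\,H(\alpha)^{-n-1}.
\]
\end{corollary}

In particular, the real numbers whose uniform exponent $\widehat w_n(\xi)$ exceeds $n$ form a set of dimension at most $1/2$. We refer to \cite{Bug} for background on these exponents.

\subsection{Earlier work}
Davenport and Schmidt \cite{DS} proved that $\DI_\e$ is null in the parabola for small $\e$. The theorem of \cite{KW} quoted above rests on the nondivergence estimates of Kleinbock and Margulis \cite{KM}. Shah \cite{Sha} proved that $\DI_\e$ is null in nondegenerate analytic curves for every $\e<1$. These results concern measure only. In the other direction, Roy \cite{Roy} constructed transcendental singular points on the parabola. Kleinbock, Moshchevitin and Weiss \cite{KMW} found totally irrational singular vectors on analytic manifolds of dimension at least two.

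Upper bounds for the dimension have mostly come from the height functions of Eskin, Margulis and Mozes \cite{EMM}. Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM} used them for the full space of matrices. Khalil \cite{Kh1} treated self-similar fractals, and Aggarwal and Ghosh \cite{AG} extended this to weighted singular matrices.

Two papers come closest to our setting. Khalil \cite{Kh2} obtained the bound $1/2$ for curves tangent to a copy of $\mathrm{SL}_2(\R)$ that lies in no proper parabolic subgroup. No curve in $\R^n$ satisfies this condition when $n\ge2$. Shah and Yang \cite{SY} bounded the dimension of singular vectors on an affine subspace in terms of a Diophantine exponent of the subspace. Theorem~\ref{thm:A} assumes nothing about the tangent spaces of $\M$, which may be extremely well approximable.

\subsection{Reduction to arcs and outline of the proof}
We deduce Theorem~\ref{thm:B} by slicing from the following statement.

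\begin{theorem}\label{thm:arc}
Let $f:[0,1]\to\R^n$ be $C^n$, with $\det(f',\dots,f^{(n)})$ nowhere zero, and let $0<\delta\le1$.
\begin{enumerate}
\item For every $s>1-\delta/2$ there is a compact set $Q\subset X$ with $\dim_H E_f(Q,\delta)\le s$.
\item The packing dimension of $E_f(\delta)$ is at most $1-\delta/(n(n+1))$.
\end{enumerate}
\end{theorem}

If $y\in\DI_\e$, then $g_\sigma u(y)\Z^N$ has a nonzero vector of length $O(\e^{1/N})$ for all large $\sigma$. Part (1) therefore gives the following.

\begin{corollary}
For $f$ as in Theorem~\ref{thm:arc}, $\ \limsup_{\e\to0}\dim_H f^{-1}(\DI_\e)\le1/2$.
\end{corollary}

Our strategy is that of \cite{Kh1}. A transversality property of the expanding coordinates fixes an exponent for each exterior power. Concavity allows these unequal exponents to be combined in one height function. A contraction inequality with a non-constant ratio then bounds the dimension.

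The obstacle is that a curve looks like a line at small scales. A rational hyperplane nearly tangent to the curve gives a lattice vector that shrinks along a whole arc, so the usual height function does not contract on average. We therefore follow many lattices at once. At scale $e^{-\sigma}$, the lattice $\Lambda_l(x,\sigma,t)$ records the contact of rational hyperplanes with the curve to order $l$, and the parameter $t\in[0,\sigma]$ interpolates between the orders $l$ and $l+1$. Derivatives were used as lattice coordinates in \cite{BKM}, and auxiliary flows of this kind appear in \cite{BNY,SY}.

If a subgroup of $\Lambda_l(x,\sigma,t)$ fails to expand, then changing $t$ makes it shorter, so it does not dominate the height. This reasoning can only fail at the wall $t=\sigma$, where $l$ changes. There we use a family of exponents depending on $\lambda\in(0,1]$, constructed in Section~\ref{sec:exp}. The corresponding height contracts at the rate $(1-\lambda)/2$, provided that the depths at the walls stay below $\lambda\sigma/2$.

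For a Frostman measure of exponent $s>1-\delta/2$ on $E_f(Q,\delta)$, contraction in turn improves the bound on these depths by a definite amount. We can then lower $\lambda$ in small steps from $1$ towards $0$, until a nonnegative quantity is forced to be negative.

We end with a question suggested by the case $\M=\R^n$.

\begin{question}\label{q:sharp}
Can $1/2$ be replaced by $n/(n+1)$ in Theorem~\ref{thm:A}?
\end{question}

\section{Preliminaries}\label{sec:prelim}
In this section we introduce the lattices used in the proof. Until Section~\ref{sec:man}, $f$ is as in Theorem~\ref{thm:arc}. Implied constants depend only on $f$ and on the parameter $\lambda$, unless a subscript says otherwise. Coordinates of $\R^N$ are indexed by $0,\dots,n$, and norms are Euclidean.

\subsection{Covolumes}
The covolume of a subgroup of rank $k$ of a lattice is the norm of the wedge product of a basis. For $\Lambda\in X$, let $e^{-\Delta_k(\Lambda)}$ be the least covolume of a subgroup of rank $k$, and put $\Delta_0=\Delta_N=0$. The least covolume is attained by a primitive subgroup. By Mahler's criterion, the sets $\{\Delta_1\le C\}$ are compact.

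For primitive subgroups $V,V'$, the product of the covolumes of $V\cap V'$ and $V+V'$ is at most the product of those of $V$ and $V'$ \cite[Lemma 5.6]{EMM}. This gives the following.

\begin{lemma}\label{lem:emm}
If $\Lambda$ has two distinct primitive subgroups of rank $k$ and covolume at most $e^{-D}$, then $\Delta_{k-j}(\Lambda)+\Delta_{k+j}(\Lambda)\ge2D$ for some $1\le j\le\min(k,N-k)$.
\end{lemma}

\subsection{Osculating lattices}
Put $f_0=1$. Let $W(x)$ be the matrix $(f_j^{(i)}(x))_{0\le i,j\le n}$, multiplied by the positive scalar that makes its determinant $\pm1$. For $1\le l\le n$ and $\sigma,t\in\R$, define
\[
a_l(\sigma,t)=e^{-(l+1)(t+l\sigma/2)/N}\operatorname{diag}\big(e^{t+l\sigma},e^{t+(l-1)\sigma},\dots,e^{t},1,\dots,1\big).
\]
This matrix has determinant $1$ and is multiplicative in $(\sigma,t)$. Set
\[
\Lambda_l(x,\sigma,t)=a_l(\sigma,t)W(x)\Z^N,\qquad \Delta_{l,k}(x,\sigma,t)=\Delta_k\big(\Lambda_l(x,\sigma,t)\big).
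\]
We let $t$ range over $T_l(\sigma)$, where $T_l(\sigma)=[0,\sigma]$ for $l<n$ and $T_n(\sigma)=\{0\}$. Consecutive families meet along a wall:
\begin{equation}\label{eq:wall}
a_l(\sigma,\sigma)=a_{l+1}(\sigma,0)\qquad(l<n).
\end{equation}
Moreover $a_1(\sigma,0)=g_\sigma$, and $W(x)u(f(x))^{-1}$ is bounded and commutes with $g_\sigma$. Hence
\begin{equation}\label{eq:real}
\Delta_{1,1}(x,\sigma,0)=\Delta_1\big(g_\sigma u(f(x))\Z^N\big)+O(1).
\end{equation}

Let $u_l(z)$ be the matrix with entries $z^{j-i}/(j-i)!$ for $0\le i\le j\le l$ that agrees with the identity elsewhere. The next lemma takes the place of self-similarity.

\begin{lemma}\label{lem:taylor}
There is a bounded function $\eta$ with $\eta(\sigma)\to0$ as $\sigma\to\infty$ and with the following property. Let $\sigma,L\ge0$ and $t\in T_l(\sigma)$. Let $x$ and $y=x+ze^{-\sigma}$ lie in $[0,1]$, with $|z|\le1$. Then
\[
a_l(\sigma+L,t)W(y)=(I+R)\,a_l(L,t)\,u_l(z)\,a_l(\sigma,0)W(x),\qquad \norm R\ll e^{nL}\big(\eta(\sigma)+e^{t-\sigma}\big).
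\]
\end{lemma}

\begin{proof}
Let $\eta(\sigma)$ be $e^{-\sigma}$ plus the modulus of continuity of $f^{(n)}$ at $e^{-\sigma}$. Let $P$ be the matrix that sends the $n$-jet at $x$ of each $F\in\operatorname{span}(f_0,\dots,f_n)$ to its $n$-jet at $y$. Then $W(y)=(1+O(\eta))PW(x)$, where the first factor is a scalar. Taylor's formula gives
\[
P_{ij}=\frac{(y-x)^{j-i}}{(j-i)!}+O\big(\eta e^{-(n-i)\sigma}\big),
\]
with the main term absent for $j<i$. So row $i$ of $Pu_l(y-x)^{-1}-I$ is
\[
O\big(e^{-(l+1-i)\sigma}\big)\ \text{ if } i\le l<n,\qquad O\big(\eta e^{-(l-i)\sigma}\big)\ \text{ if } i\le l=n,\qquad O(\eta)\ \text{ if } i>l.
\]
Conjugation by $a_l(\sigma+L,t)$ multiplies the entries of row $i$ by at most $e^{t+(l-i)(\sigma+L)}$ if $i\le l$, and by at most $1$ if $i>l$. It remains to note that $a_l(\sigma,0)u_l(y-x)=u_l(z)a_l(\sigma,0)$.
\end{proof}

When $L=0$, the matrix $I+R$ is bounded and has determinant $\pm1$, so its inverse is bounded too. Thus, if $|y-x|\le e^{-\sigma}$ and $t\in T_l(\sigma)$, then for all $\sigma',t'$,
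\begin{equation}\label{eq:lip}
|\Delta_{l,k}(y,\sigma',t')-\Delta_{l,k}(x,\sigma,t)|\ll1+|\sigma'-\sigma|+|t'-t|.
\end{equation}
The same estimate holds for the logarithm of the covolume of each fixed subgroup of $\Z^N$. Also $|\Delta_{l,k}(x,\sigma,t)|\ll1+\sigma$ for $t\in T_l(\sigma)$.

\section{A Contraction Hypothesis on Trees of Intervals}\label{sec:tree}
This section isolates the probabilistic part of the argument, which is a variant of \cite[\S3]{Kh1} for Frostman measures.

Fix $L>0$ such that $e^L$ is an integer. Let $\D_j$ be the partition of $[0,1)$ into half-open intervals of length $e^{-jL}$, and let $J_j(x)\in\D_j$ contain $x$. The children of $J\in\D_j$ are the elements of $\D_{j+1}$ inside $J$. For a function $h:\bigcup_j\D_j\to[1,\infty)$, let $\mathcal Ah(J)$ be the mean of $h$ over the children of $J$.

\begin{definition}\label{def:CH}
Let $0\le\beta\le1$ and $\e>0$. The function $h$ satisfies the \textbf{$(\beta,\e)$-contraction hypothesis} on a family $\G\subset\bigcup_j\D_j$ if for all $J\in\G$,
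\[
\mathcal Ah(J)\le\begin{cases}e^{(\e-\beta)L}h(J)&\text{if }h(J)\ge e^L,\\ e^{\e L}h(J)&\text{otherwise.}\end{cases}
\]
\end{definition}

Let $\mathcal N(J)$ be the number of proper ancestors $J'$ of $J$ with $h(J')\ge e^L$.

\begin{theorem}\label{thm:tree}
Suppose that $h$ satisfies the $(\beta,\e)$-contraction hypothesis on $\G$.
\begin{enumerate}
\item Let $\mu$ be a finite measure with $\mu(J)\le C|J|^s$ for all intervals $J$. For $\mu$-almost every $x$ such that $J_j(x)\in\G$ for all large $j$,
\[
\limsup_{j\to\infty}\left(\frac{\log h(J_j(x))}{jL}+\beta\,\frac{\mathcal N(J_j(x))}{j}\right)\le1-s+\e .
\]
\item If $\G$ contains $\D_j$ for all large $j$, then $\{x:\liminf_j\mathcal N(J_j(x))/j\ge\delta\}$ has packing dimension at most $1-\beta\delta+\e$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $m(J)=|J|^{1+\e}e^{\beta L\mathcal N(J)}h(J)$. The hypothesis says that the sum of $m$ over the children of any $J\in\G$ is at most $m(J)$. Fix $j_0$. For $j\geq j_0$, let $\mathcal T_j$ consist of those $J\in\D_j$ whose ancestors in $\D_{j_0},\dots,\D_{j-1}$ all lie in $\G$. By induction,
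\begin{equation}\label{eq:mass}
\sum_{J\in\mathcal T_j}m(J)\le C_0:=\sum_{J\in\D_{j_0}}m(J).
\end{equation}

The intervals $J\in\mathcal T_j$ with $m(J)\ge j^2\mu(J)$ have total $\mu$-measure at most $C_0/j^2$. By the Borel--Cantelli lemma, almost every $x$ with $J_j(x)\in\G$ for all $j\ge j_0$ satisfies $m(J_j(x))\le Cj^2e^{-sjL}$ for large $j$. Taking logarithms and letting $j_0$ vary proves (1).

In (2) we have $\mathcal T_j=\D_j$ once $j_0$ is large. Let $\delta'<\delta$. Since $h\ge1$, \eqref{eq:mass} shows that at most $C_0e^{(1+\e-\beta\delta')jL}$ intervals $J\in\D_j$ have $\mathcal N(J)\ge\delta'j$. So the set in (2) is covered by countably many sets of upper box dimension at most $1+\e-\beta\delta'$. Let $\delta'\to\delta$.
\end{proof}

\section{Transversality via Wronskians}\label{sec:trans}
Here we show that the most expanded coordinate of a decomposable vector can be small only near boundedly many points. This plays the role of \cite[\S4]{Kh1}.

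\subsection{The grading}
Fix $1\le l,k\le n$, and put $b=l+1$ and $\theta=k/N$. Split $\R^N=\R^b\oplus\R^{N-b}$ after the coordinate of index $l$. Every $w\in\bigwedge^k\R^N$ is then an orthogonal sum
\[
w=\sum_{i=0}^bw_i,\qquad w_i\in\bigwedge\nolimits^i\R^b\otimes\bigwedge\nolimits^{k-i}\R^{N-b}.
\]
The matrices $a_l(\sigma,t)$ and $u_l(z)$ preserve this grading, and $a_l(0,t)w_i=e^{(i-\theta b)t}w_i$.

\begin{lemma}\label{lem:newton}
If $w\neq0$ is decomposable, then the indices $i$ with $w_i\ne0$ are consecutive, and $i\mapsto\log\norm{w_i}$ is concave on them.
\end{lemma}

\begin{proof}
After scaling, $w$ is the wedge product of the columns of an $N\times k$ matrix with orthonormal columns. Let $B$ be the block formed by its first $b$ rows, and let $s_1,\dots,s_k\in[0,1]$ be the eigenvalues of $B^{\mathsf T}B$. By the Cauchy--Binet formula,
\[
\sum_i\norm{w_i}^2Y^i=\det\big(YB^{\mathsf T}B+I-B^{\mathsf T}B\big)=\prod_{j=1}^k(s_jY+1-s_j).
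\]
The lemma follows from Newton's inequalities for polynomials with only real roots.
\end{proof}

\subsection{Transversality}
As $S$ ranges over the $i$-element subsets of $\{0,\dots,l\}$, the least and greatest values of $\sum_{j\in S}(l-j)$ are
\begin{equation}\label{eq:alpha}
\alpha_i^-=\frac{il}2-\frac{i(b-i)}2,\qquad \alpha_i^+=\frac{il}2+\frac{i(b-i)}2 .
\end{equation}
Both are nonnegative and nondecreasing in $i\in\{0,\dots,b\}$. The greatest value is attained at $S=\{0,\dots,i-1\}$.

\begin{proposition}[Transversality]\label{prop:trans}
Let $w\ne0$ be decomposable and let $L\ge1$. There is a function $r:[0,1]\to[0,L]$ such that, for all $z\in[0,1]$, $t\in\R$ and $0\le i\le b$,
\begin{equation}\label{eq:trans}
\log\norm{a_l(L,t)u_l(z)w}\ge\log\norm{w_i}+(i-\theta b)t-\tfrac12\theta lbL+\alpha_i^-r(z)+\alpha_i^+(L-r(z))-O(1).
\end{equation}
If $e^L$ is an integer, the mean of $e^{r(z)}$ over $z\in e^{-L}\Z\cap[0,1)$ is $O(L)$.
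\end{proposition}

\begin{proof}
Fix $i$ with $w_i\ne0$. Write $w_i=\sum_Sv_S\wedge e_S$, where $v_S\in\bigwedge^i\R^b$ and the $e_S$ are the basic monomials of $\bigwedge^{k-i}\R^{N-b}$. Each $v_S$ is obtained from $w$ by contracting with a monomial and projecting to $\R^b$, so it is decomposable. Let $v$ be the longest of the $v_S$. Then $\norm v\gg\norm{w_i}$.

Identify $(p_0,\dots,p_l)\in\R^b$ with the polynomial $P(z)=\sum p_jz^j/j!$. Then $u_l(z)$ sends $P$ to $(P(z),\dots,P^{(l)}(z))$. If $v/\norm v=P_1\wedge\dots\wedge P_i$, the coordinate of $u_l(z)v/\norm v$ indexed by $\{0,\dots,i-1\}$ is therefore the Wronskian $\mathcal W_i(z)$ of $P_1,\dots,P_i$. (For $i=0$ we put $\mathcal W_0=1$.) This is a nonzero polynomial of degree at most $i(b-i)$. By compactness of the Grassmannian, its largest coefficient is $\gg1$.

Let $Z$ be the set of complex roots of all the $\mathcal W_i$. It has at most $N^3$ elements. Factoring $\mathcal W_i$ gives
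\[
|\mathcal W_i(z)|\gg\min(1,\operatorname{dist}(z,Z))^{i(b-i)}\qquad(0\le z\le1).
\]
Define $r$ by $e^{-r(z)}=\max\big(e^{-L},\min(1,\operatorname{dist}(z,Z))\big)$. Considering first the coordinate just described, and then the whole vector $u_l(z)v$, we obtain
\[
\norm{a_l(L,t)u_l(z)w}\gg\norm{w_i}\,e^{(i-\theta b)t-\theta lbL/2}\max\big(e^{\alpha_i^+L}|\mathcal W_i(z)|,\ e^{\alpha_i^-L}\big).
\]
Since $\alpha_i^+-\alpha_i^-=i(b-i)$, the first entry of the maximum gives \eqref{eq:trans} when $r(z)<L$, and the second gives it when $r(z)=L$. The last assertion follows by summing a harmonic series around each point of $Z$.
\end{proof}

\section{Choice of Exponents and Expansion}\label{sec:exp}
We now choose the exponents, and prove an expansion estimate with the same rate for all $l$ and $k$. Fix $0<\lambda\le1$ and put
\[
\beta=\frac{1-\lambda}2 .
\]

\subsection{The exponents}
For $b\ge2$, let $G_b:[0,1]\to\R$ be the piecewise linear function with nodes
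\[
G_b(i/b)=\frac{i(b-i)}{b(b-1)},\qquad 0\le i\le b .
\]
It is concave. Its slopes are $(b-2i-1)/(b-1)$, which lie in $[-1,1]$. For $0\le\theta\le1$, let $\gamma_b(\theta)$ be the largest $\gamma$ such that $(\theta,\gamma)$ lies in the convex set
\[
\{(y+\lambda\gamma,\gamma):\ 0\le y\le1,\ 0\le\gamma\le G_b(y)\}.
\]
Define
\[
c_{l,k}=l(l+1)\,\gamma_{l+1}(k/N)\qquad(1\le l\le n,\ 0\le k\le N).
\]

\begin{lemma}\label{lem:exponents}
The numbers $c_{l,k}$ lie in $[0,N^2]$ and have the following properties.
\begin{enumerate}
\item $k\mapsto c_{l,k}$ is concave.
\item $c_{l+1,k}\le\frac{l+2}{l}\,c_{l,k}$ for $l<n$.
\item For $1\le k\le n$, $c_{l,k}$ is a positive continuous function of $\lambda\in[0,1]$.
\item For $1\le k\le n$, put $c=c_{l,k}$ and $\nu=\theta b-\lambda c/l$, where $b=l+1$ and $\theta=k/N$. Then $0<\nu<b$, and $c$ is the value at $\nu$ of the piecewise linear interpolation of $i\mapsto i(b-i)$.
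\end{enumerate}
\end{lemma}

\begin{proof}
The bound follows from $G_b\le1$, and (1) from convexity of the set defining $\gamma_b$.

For (2) it suffices to show that $G_{b+1}\le G_b$. For $1\le i\le b$,
\[
\frac i{b+1}=\frac i{b+1}\cdot\frac{i-1}b+\frac{b+1-i}{b+1}\cdot\frac ib ,
\]
and hence
\[
G_b\Big(\frac i{b+1}\Big)=\frac{i(i-1)(b+1-i)+(b+1-i)\,i\,(b-i)}{(b+1)b(b-1)}=G_{b+1}\Big(\frac i{b+1}\Big).
\]
Thus $G_{b+1}$ interpolates the concave function $G_b$, and so lies below it.

The map $y\mapsto y+\lambda G_b(y)$ is strictly increasing, except that for $\lambda=1$ it equals $1$ on the last linear piece. So for $0<\theta<1$ the equation $y+\lambda G_b(y)=\theta$ has a unique solution $y\in(0,1)$, which depends continuously on $\lambda$, and $\gamma_b(\theta)=G_b(y)$. This proves (3). It also proves (4), because $\nu=by$.
\end{proof}

\subsection{Expansion of a single vector}
For $1\le l,k\le n$ and $0\ne w\in\bigwedge^k\R^N$, set
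\[
p_w(t)=-\frac{\log\norm{a_l(0,t)w}}{c_{l,k}}-\frac{\lambda t}l .
\]

\begin{proposition}\label{prop:expand}
There is $K=K(n,\lambda)\ge N$ with the following property. Let $w\ne0$ be decomposable, let $L\ge1$ and $t'\ge0$, and let $r$ be given by Proposition~\ref{prop:trans}. Then there is $t\ge0$ with $|t-t'|\le KL$ such that
\[
p_{a_l(L,0)u_l(z)w}(t')\le p_w(t)+r(z)-\beta L+O(1)\qquad(0\le z\le1).
\]
If $l=n$ and $t'=0$, one can take $t=0$.
\end{proposition}

\begin{proof}
Let $c,\nu$ be as in Lemma~\ref{lem:exponents}(4). Choose $\vartheta\in(0,1]$ such that $|i-\nu|\ge\vartheta$ for all integers $i\ne\nu$ and all $l,k$. Put $K=2N^2/\vartheta$. Consider the convex piecewise linear function
\[
\psi(t)=\max_i\big(\log\norm{w_i}+(i-\nu)t\big),\qquad t\ge0 .
\]
Then $c\,p_w(t)=-\psi(t)+O(1)$. Call $i$ \emph{active} at $t$ if it attains the maximum. Write $p'$ for the left side of the desired inequality and $r$ for $r(z)$. By \eqref{eq:trans}, for every $i$,
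\begin{equation}\label{eq:each}
c\,p'\le-\big(\log\norm{w_i}+(i-\nu)t'\big)+\tfrac12\theta lbL-\alpha_i^-r-\alpha_i^+(L-r)+O(1).
\end{equation}

Let $\bar\alpha^\pm$ be the value at $\nu$ of the piecewise linear interpolation of $i\mapsto\alpha_i^\pm$. By \eqref{eq:alpha} and Lemma~\ref{lem:exponents}(4), $\bar\alpha^\pm=(\nu l\pm c)/2$. Since $(\theta b-\nu)l=\lambda c$,
\begin{equation}\label{eq:rate}
\tfrac12\theta lbL-\bar\alpha^-r-\bar\alpha^+(L-r)=\tfrac12\lambda cL+\tfrac12cr-\tfrac12c(L-r)=c\,(r-\beta L).
\end{equation}
In each of the following three cases we show that $c\,p'\le-\psi(t)+c(r-\beta L)+O(1)$.

\emph{Case 1: $\psi$ attains its minimum at some $t>0$ with $|t-t'|\le KL$.} There are active indices $i_1\le\nu\le i_2$ at $t$. By Lemma~\ref{lem:newton}, all indices between them are active, including $\lfloor\nu\rfloor$ and $\lceil\nu\rceil$. Average \eqref{eq:each} over these two indices with the weights whose mean is $\nu$. The average of $\log\norm{w_i}+(i-\nu)t'$ does not depend on $t'$, so it equals $\psi(t)$. Now apply \eqref{eq:rate}.

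\emph{Case 2: $\psi$ attains its minimum at $t=0$, and $t'\le KL$.} Some $i\ge\nu$ is active at $0$. For this index, $(i-\nu)t'\ge0$ and $\alpha_i^\pm\ge\bar\alpha^\pm$, so \eqref{eq:each} and \eqref{eq:rate} apply again. If $l=n$, then $w=w_k$ and $k=\theta b>\nu$. The situation $l=n$, $t'=0$ therefore falls under this case.

\emph{Case 3: $\psi$ has no minimum point within distance $KL$ of $t'$.} Every nonzero slope of $\psi$ has absolute value at least $\vartheta$. So one of the points $t=t'\pm KL$ satisfies $t\ge0$ and $\psi(t)\le\psi(t')-2N^2L$. Using \eqref{eq:each} for an index active at $t'$, we get
\[
c\,p'\le-\psi(t')+N^2L+O(1)\le-\psi(t)-N^2L+O(1).
\]
This suffices, because $c\beta\le N^2$ and $r\ge0$.
\end{proof}

\section{The Height Function and Its Integral Inequality}\label{sec:height}
In this section we assemble the estimates for single vectors into a function that satisfies Definition~\ref{def:CH}, and we prove Theorem~\ref{thm:arc}.

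\subsection{Definition of the height}
Let $L$ be large, with $e^L$ an integer, and let $A=A(L)>0$ be the constant chosen in the next lemma. Define
\[
\varphi_{l,k}(x,\sigma,t)=\exp\left(\frac{\Delta_{l,k}(x,\sigma,t)-Ak(N-k)}{c_{l,k}}-\frac{\lambda t}l\right)\quad(1\le k\le n),\qquad \varphi_{l,0}(x,\sigma,t)=e^{-\lambda t/l}.
\]
Let $J\in\D_j$ have left endpoint $x$, and put $\sigma=jL$. For $1\le q\le n$, set
\[
h_q(J)=\sum_{l=q}^n\sum_{k=0}^n\ \sum_{t\in T_l(\sigma)\cap\Z}\varphi_{l,k}(x,\sigma,t).
\]
Let $h^*(J)$ be the sum defining $h_1(J)$ with each $\varphi_{l,k}$ raised to the power
\[
\omega_l=\frac{l(l+1)}{n(n+1)}\le1 .
\]
Both functions are at least $1$. We call $J$ \textbf{$q$-admissible} if
\begin{equation}\label{eq:adm}
\frac{\Delta_{l,k}(x,\sigma,0)}{c_{l,k}}\le\frac{\lambda\sigma}2-\sqrt\sigma\qquad\text{for all }q<l\le n,\ 1\le k\le n .
\end{equation}

\subsection{The integral inequality}
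We first treat the terms away from the walls.

\begin{lemma}\label{lem:term}
For every large $L$ there are $A$ and $\sigma_0$ such that the following holds. Let $\sigma\ge\sigma_0$ and $1\le l,k\le n$, and let $[x,x+e^{-\sigma})\subset[0,1]$. Let $t'\in T_l(\sigma)\cap\Z$, and assume $t'\le\sigma-KL$ if $l<n$. Then there are $t\in T_l(\sigma)\cap\Z$ with $|t-t'|\le KL+1$, and a function $r$ as in Proposition~\ref{prop:trans}, such that for all $y=x+ze^{-\sigma}$ with $0\le z<1$,
\[
\varphi_{l,k}(y,\sigma+L,t')\ll e^{r(z)-\beta L}\varphi_{l,k}(x,\sigma,t)+e^{-L}\max_{0\le k'\le n}\varphi_{l,k'}(x,\sigma,t').
\]
\end{lemma}

\begin{proof}
Let $V_0\subset\Z^N$ be a primitive subgroup of rank $k$ of least covolume in $\Lambda_l(x,\sigma,t')$. Let $v$ be the wedge product of a basis of $V_0$. Apply Proposition~\ref{prop:expand} to $w=a_l(\sigma,0)W(x)v$, and round the resulting $t$ down to an integer. This changes $p_w(t)$ by $O(1)$, and $t\in T_l(\sigma)$. Given $y$, let $V$ be a primitive subgroup of rank $k$ of least covolume in $\Lambda_l(y,\sigma+L,t')$.

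Suppose that $V=V_0$. Since $K\ge n+1$, the matrix $R$ in Lemma~\ref{lem:taylor}, applied with $t'$, has norm at most $1/2$ when $L$ and then $\sigma_0$ are large. Hence
\begin{align*}
\log\varphi_{l,k}(y,\sigma+L,t')+\frac{Ak(N-k)}{c_{l,k}}&=p_{a_l(L,0)u_l(z)w}(t')+O(1)\\
&\le p_w(t)+r(z)-\beta L+O(1).
\end{align*}
As $p_w(t)\le\log\varphi_{l,k}(x,\sigma,t)+Ak(N-k)/c_{l,k}$, we obtain the first term of the bound.

Suppose that $V\ne V_0$. By \eqref{eq:lip} there is a constant $C$ such that both subgroups have covolume at most $e^{-D}$ in $\Lambda_l(x,\sigma,t')$, where $D=\Delta_{l,k}(y,\sigma+L,t')-CL$. Put
\[
\widetilde\Delta_{k'}=\Delta_{l,k'}(x,\sigma,t')-Ak'(N-k'),\qquad \Phi=\max\Big(0,\max_{1\le k'\le n}\widetilde\Delta_{k'}/c_{l,k'}\Big).
\]
Then $\widetilde\Delta_{k'}\le c_{l,k'}\Phi$ for all $0\le k'\le N$. By Lemmas~\ref{lem:emm} and~\ref{lem:exponents}(1), there is $j\ge1$ with
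\[
2\big(D-Ak(N-k)\big)+2Aj^2\le\widetilde\Delta_{k-j}+\widetilde\Delta_{k+j}\le2c_{l,k}\Phi .
\]
Take $A=(C+N^2)L$. Then $\log\varphi_{l,k}(y,\sigma+L,t')\le\Phi-\lambda t'/l-L$, which gives the second term.
\end{proof}

\begin{theorem}\label{thm:ineq}
For every large $L$ there is $j_0$ such that, for all $j\ge j_0$ and $J\in\D_j$:
\begin{enumerate}
\item if $J$ is $q$-admissible, then $\mathcal Ah_q(J)\ll L^2e^{-\beta L}h_q(J)+1$;
\item $\mathcal Ah^*(J)\ll L^2e^{-\omega_1\beta L}h^*(J)+1$.
\end{enumerate}
The implied constants do not depend on $L$.
\end{theorem}

\begin{proof}
Let $x$ be the left endpoint of $J$, let $\sigma=jL$, and let $y$ run over the left endpoints of the children of $J$. We divide the terms $\varphi_{l,k}(y,\sigma+L,t')$ into three groups.

The terms with $k=0$ form geometric series and contribute $O(1)$.

Next take the terms covered by Lemma~\ref{lem:term}. The mean of $e^{r(z)}$ is $O(L)$, and each $t$ arises from $O(L)$ values of $t'$. So these terms contribute $O(L^2e^{-\beta L}h_q(J))$ in (1). For (2), raise the bound of the lemma to the power $\omega_l\in[\omega_1,1]$ and use subadditivity. The contribution is $O(L^2e^{-\omega_1\beta L}h^*(J))$.

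There remain $O(L)$ terms, all with $k\ge1$, $l<n$ and $|t'-\sigma|\le KL$. For such a term put
\[
\Phi=\max\big(0,\Delta_{l+1,k}(x,\sigma,0)/c_{l+1,k}\big).
\]
By \eqref{eq:lip}, \eqref{eq:wall} and Lemma~\ref{lem:exponents}(2),
\begin{equation}\label{eq:atwall}
\log\varphi_{l,k}(y,\sigma+L,t')\le\frac{l+2}l\,\Phi-\frac{\lambda\sigma}l+O_L(1)=\Phi+\frac2l\Big(\Phi-\frac{\lambda\sigma}2\Big)+O_L(1).
\end{equation}
In (1) we have $\Phi\le\log h_q(J)+O_L(1)$, and \eqref{eq:adm} gives $\Phi\le\lambda\sigma/2-\sqrt\sigma$ for large $\sigma$. So the term is at most $e^{-L}h_q(J)$ when $j$ is large. In (2), multiply \eqref{eq:atwall} by $\omega_l$. Since $\omega_l(l+2)/l=\omega_{l+1}$ and $\omega_{l+1}\Phi\le\log h^*(J)+O_L(1)$, the term is at most $e^{-L}h^*(J)$ when $j$ is large.
\end{proof}

Given $\e>0$, take $L$ so large that the implied constants in Theorem~\ref{thm:ineq}, multiplied by $L^2$, are at most $e^{\e L}/2$. Then $h_q$ satisfies the $(\beta,\e)$-contraction hypothesis on the $q$-admissible intervals of large generation. Likewise $h^*$ satisfies the $(\omega_1\beta,\e)$-contraction hypothesis on all intervals of large generation.

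By \eqref{eq:real} and \eqref{eq:lip}, there is a compact set $Q=Q(\lambda,\e)$ with the following property. If $g_\sigma u(f(x))\Z^N\notin Q$ for some $\sigma\in[jL,(j+1)L]$, then $h_1$ and $h^*$ are both at least $e^L$ at $J_j(x)$. For either function, therefore,
\begin{equation}\label{eq:freq}
\liminf_{j\to\infty}\mathcal N(J_j(x))/j\ge\delta\qquad\text{for all }x\in E_f(Q,\delta)\cap[0,1).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:arc}}
For part (2), apply Theorem~\ref{thm:tree}(2) to $h^*$ and use \eqref{eq:freq}. The packing dimension of $E_f(\delta)$ is at most $1-\omega_1\beta\delta+\e$. Letting $\e$ and $\lambda$ tend to $0$ gives the bound $1-\delta/(n(n+1))$.

For part (1), write $s=1-\delta/2+2\e$ with $\e>0$. For $1\le q\le n$ define
\[
\Theta_{\lambda,q}(x)=\limsup_{\sigma\to\infty}\ \frac1\sigma\max\left(0,\ \max_{\substack{q\le l\le n,\ 1\le k\le n\\ t\in T_l(\sigma)}}\Big(\frac{\Delta_{l,k}(x,\sigma,t)}{c_{l,k}}-\frac{\lambda t}l\Big)\right),
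\]
and put $\Theta_{\lambda,n+1}=0$. These quantities are nonnegative and nonincreasing in $q$, and they do not depend on $L$. The sum defining $h_q$ has $O(1+\sigma)$ terms. So \eqref{eq:lip} gives two facts:
\begin{itemize}
\item $\Theta_{\lambda,q}(x)=\limsup_j\,(jL)^{-1}\log h_q(J_j(x))$;
\item if $\Theta_{\lambda,q+1}(x)<\lambda/2$, then $J_j(x)$ is $q$-admissible for all large $j$.
\end{itemize}

By Lemma~\ref{lem:exponents}(3) and the bound $|\Delta_{l,k}|\ll1+\sigma$, the function $\lambda\mapsto\Theta_{\lambda,1}(x)-\lambda/2$ is uniformly continuous on $(0,1]$, uniformly in $x$. Choose $1=\lambda_0>\lambda_1>\dots>\lambda_m>0$ with $\lambda_m<2\e$, so closely spaced that this function changes by less than $\e$ between consecutive $\lambda_i$. Let $Q=\bigcup_iQ(\lambda_i,\e)$.

Suppose that $\dim_HE_f(Q,\delta)>s$. By Frostman's lemma, the Borel set $E_f(Q,\delta)\cap[0,1)$ carries a probability measure $\mu$ with $\mu(J)\le C|J|^s$ for all intervals $J$. We claim that for each $0\le i\le m$,
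\begin{equation}\label{eq:claim}
\Theta_{\lambda_i,1}(x)\le\frac{\lambda_i}2-\e\qquad\text{for $\mu$-almost every }x .
\end{equation}

First let $\lambda=\lambda_0=1$, so that $\beta=0$. If $\Theta_{1,q+1}<1/2$ almost everywhere, then Theorem~\ref{thm:tree}(1) applied to $h_q$ gives
\[
\Theta_{1,q}\le1-s+\e=\frac\delta2-\e\le\frac12-\e
\]
almost everywhere. Since $\Theta_{1,n+1}=0$, downward induction on $q$ proves \eqref{eq:claim} for $i=0$.

Now assume \eqref{eq:claim} for some $i<m$, and let $\lambda=\lambda_{i+1}$. By the spacing of the $\lambda_i$, we have $\Theta_{\lambda,2}\le\Theta_{\lambda,1}<\lambda/2$ almost everywhere. So Theorem~\ref{thm:tree}(1) applies to $h_1$. Together with \eqref{eq:freq}, it gives
\[
\Theta_{\lambda,1}\le1-s+\e-\frac{(1-\lambda)\delta}2=\frac{\lambda\delta}2-\e\le\frac\lambda2-\e
\]
almost everywhere. This proves the claim.

For $i=m$, \eqref{eq:claim} says that $\Theta_{\lambda_m,1}<0$ almost everywhere, which is impossible. Hence $\dim_HE_f(Q,\delta)\le s$.\qed

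\section{From Arcs to Manifolds}\label{sec:man}
In this section we deduce the remaining results of the introduction. Observe that $f$ is nondegenerate at $x$ if and only if no nontrivial linear combination of $1,f_1,\dots,f_n$ has zero Taylor series at $x$.

\subsection{A fibering lemma}
The following is a formal version of Sprind\v zuk's fibering lemma. We include the short proof.

\begin{lemma}\label{lem:fiber}
If $f$ is nondegenerate at $0\in\R^d$, then there are positive integers $D_2,\dots,D_d$ such that $z\mapsto f(z,z^{D_2},\dots,z^{D_d})$ is nondegenerate at $0$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a finite-dimensional space of formal power series in $x_1,\dots,x_d$, where $d\ge2$. By induction on $d$, it suffices to show that the substitution $x_d=x_1^D$ is injective on $\mathcal F$ for large $D$.

Write a nonzero $F\in\mathcal F$ as $x_d^j(F_j+x_dF_{j+1}+\cdots)$, where the $F_i$ are series in $x_1,\dots,x_{d-1}$ and $F_j\ne0$. Only finitely many $j$ occur, and for each of them $F_j$ lies in a finite-dimensional space. So the order of vanishing of $F_j$ is less than some $D$ independent of $F$. After the substitution, $F$ becomes $x_1^{Dj}$ times the sum of $F_j$ and terms of order at least $D$. This is not zero.
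\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
Suppose first that $d=1$. At any point $x_0$, the span of $1,f_1,\dots,f_n$ has a basis with distinct finite orders of vanishing. The leading Taylor coefficient of its Wronskian is a nonzero multiple of the Vandermonde determinant of these orders. So $\det(f',\dots,f^{(n)})$ has only isolated zeros. Apart from a countable set, $U$ is thus a countable union of compact intervals to which Theorem~\ref{thm:arc} applies after an affine change of variable. This proves Theorem~\ref{thm:B} for $d=1$.

Now let $d\ge2$. It suffices to prove the bound near a given point, which we take to be $0$. With the $D_i$ from Lemma~\ref{lem:fiber}, precompose $f$ with the diffeomorphism
\[
(x_1,\dots,x_d)\mapsto(x_1,x_2+x_1^{D_2},\dots,x_d+x_1^{D_d}).
\]
The restriction of $f$ to the first axis is now nondegenerate at $0$. This is an open condition on the point and the direction. So there are a ball $B$ about $0$ and a nonempty open set of directions such that $f$ is nondegenerate on $B\cap\ell$ for every line $\ell$ in one of these directions.

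Suppose that $\dim_H(E_f(\delta)\cap B)>s>d-\delta/2$. This Borel set then contains a compact set $E$ with $0<\mathcal H^s(E)<\infty$. Since $s>d-1$, the Marstrand--Mattila slicing theorem \cite[Theorem 10.10]{Mat} applies: in almost every direction, a set of lines of positive measure meets $E$ in dimension $s-d+1$. As $s-d+1>1-\delta/2$, this contradicts the case $d=1$. Theorem~\ref{thm:B} follows.

By Dani's correspondence, $f^{-1}(\Sing(n))\subset E_f(1)$. Applying Theorem~\ref{thm:B} to countably many charts of $\M$ proves Theorem~\ref{thm:A}.\qed

\subsection{Proof of Corollary~\ref{cor:wir}}
Let $\mathcal E$ consist of the real algebraic numbers and of all $\xi$ such that $(\xi,\dots,\xi^n)$ is singular for some $n$. Theorem~\ref{thm:A} gives $\dim_H\mathcal E\le1/2$. The rest of the argument is classical; compare \cite{Bug}.

Fix $\xi\notin\mathcal E$ and $n$, and take $f(x)=(x,\dots,x^n)$. Implied constants now depend on $\xi$ and $n$. By \eqref{eq:real}, the lattices $g_\sigma W(\xi)\Z^N$ stay in a compact set along a sequence $\sigma\to\infty$. Each of them has a bounded basis. Since its determinant is $\pm1$, some basis vector has coordinate of index $1$ of size $\gg1$.

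With $H=e^{\sigma/N}$, this vector corresponds to an integer polynomial $P$ of degree at most $n$ and height $O(H)$, with
\[
|P(\xi)|\ll H^{-n},\qquad |P'(\xi)|\gg H .
\]
As $P''=O(H)$ near $\xi$, for large $H$ the polynomial $P$ has a real root $\alpha$ with $|\xi-\alpha|\ll H^{-n-1}$. The minimal polynomial of $\alpha$ divides $P$, so $H(\alpha)\ll H$. Finally, $\xi$ is transcendental, so infinitely many distinct $\alpha$ arise.\qed

\begin{thebibliography}{KKLM17}

\bibitem[AG26]{AG} G. Aggarwal and A. Ghosh, \emph{On the packing dimension of weighted singular matrices on fractals}, Adv. Math. \textbf{493} (2026), 110931.

\bibitem[BKM01]{BKM} V. Bernik, D. Kleinbock and G. A. Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}, Int. Math. Res. Not. (2001), no.~9.

\bibitem[BNY22]{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{Winning property of badly approximable points on curves}, Duke Math. J. \textbf{171} (2022).

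\bibitem[Bug04]{Bug} Y. Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge University Press, 2004.

\bibitem[CC16]{CC} Y. Cheung and N. Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. \textbf{165} (2016), 2273--2329.

\bibitem[Che11]{Che} Y. Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. \textbf{173} (2011), 127--167.

\bibitem[Dan85]{Dan} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. \textbf{359} (1985), 55--89.

\bibitem[DFSU24]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. \textbf{437} (2024), 109435.

\bibitem[DS70]{DS} H. Davenport and W. M. Schmidt, \emph{Dirichlet's theorem on diophantine approximation. II}, Acta Arith. \textbf{16} (1970).

\bibitem[EMM98]{EMM} A. Eskin, G. A. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

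\bibitem[Kha20a]{Kh1} O. Khalil, \emph{Singular vectors on fractals and projections of self-similar measures}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[Kha20b]{Kh2} O. Khalil, \emph{Bounded and divergent trajectories and expanding curves on homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[KKLM17]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. \textbf{133} (2017).

\bibitem[KM98]{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[KMW21]{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, Israel J. Math. \textbf{245} (2021).

\bibitem[KW05]{KW} D. Kleinbock and B. Weiss, \emph{Friendly measures, homogeneous flows and singular vectors}, Contemp. Math. \textbf{385} (2005).

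\bibitem[Mat95]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[Roy04]{Roy} D. Roy, \emph{Approximation to real numbers by cubic algebraic integers. I}, Proc. London Math. Soc. \textbf{88} (2004).

\bibitem[Sha09]{Sha} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. \textbf{177} (2009).

\bibitem[SY24]{SY} N. A. Shah and P. Yang, \emph{An upper bound of the Hausdorff dimension of singular vectors on affine subspaces}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem[Wir61]{Wir} E. Wirsing, \emph{Approximation mit algebraischen Zahlen beschr\"ankten Grades}, J. Reine Angew. Math. \textbf{206} (1961).

\end{thebibliography}

\end{document}
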